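\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\coAlg}{coAlg}
\DeclareMathOperator{\Act}{Act}
\DeclareMathOperator{\Am}{Am}
\DeclareMathOperator{\Br}{Bar}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}
\def\bbS{{\mathbb S}}\def\bbZ{{\mathbb Z}}\def\bbF{{\mathbb F}}
\def\bbC{{\mathbb C}}\def\bbT{{\mathbb T}}\def\calC{{\mathcal C}}
\def\HH{{\it HH}}\def\ot{\otimes}\def\frz{{\mathfrak z}}

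\title[Centers of centers]{Centers of centers and infinitesimal cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Center, Hochschild complex, $E_n$-algebra, Deligne's conjecture, infinitesimal cohomology}
\subjclass[2020]{Primary 18N70, 16E40, secondary 13D03, 14F30, 55P43}

\begin{document}

\begin{abstract}
The homotopy center of an $E_n$-algebra is an $E_{n+1}$-algebra, so it has a homotopy center of its own. We prove that, for a local complete intersection, this double center is Grothendieck's infinitesimal cohomology. The result holds for every $n\geq1$, in every characteristic, and also over the sphere spectrum. Examples of double centers include the singular cohomology of a smooth complex variety, the rings of Witt vectors, Fontaine's ring $A_{\rm inf}$ and the sphere spectrum itself, which is the center of the center of the integers. It follows that Deligne's conjecture is optimal for every local complete intersection that is not \'etale. For Artinian monomial algebras over $\bbC$ and $n=1$, we show that the complete intersection hypothesis is also necessary.
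\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

The question behind this paper comes from the reading of Deligne's conjecture proposed by Batanin and Markl \cite{BM1}. For them the Hochschild complex is a homotopy center, and taking the center is a general device for gaining one categorical dimension. It turns a monoid into a duoid up to homotopy \cite{BM2}, and they conjectured that it turns an $n$-oid into an $(n+1)$-oid. Over a symmetric monoidal base this is the higher Deligne conjecture of Kontsevich \cite{Ko}, which is a theorem \cite{HKV,Fr,HA}: the center $Z_n(A)$ of an $E_n$-algebra $A$ is an $E_{n+1}$-algebra. Such a device can be applied twice. What is the center of a center?

For ordinary centers of ordinary algebras, the second step changes nothing. For complex fusion categories it leaves nothing, because the Drinfeld center is nondegenerate \cite{Mu}. Kong, Wen and Zheng argued that the same triviality should hold for topological orders in all dimensions \cite{KWZ}. We show that for homotopy centers in commutative algebra the answer is a classical cohomology theory. If $A$ is a commutative algebra over a ring $R$, or the structure sheaf of an $R$-scheme, and its cotangent complex is perfect, then
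\begin{equation}\label{main}
Z_{n+1}\big(Z_n(A)\big)\simeq\Inf(A/R)\quad\mbox{for every }n\geq1.
\end{equation}
Here $\Inf(A/R)$ is the infinitesimal cohomology of Grothendieck \cite{Gr}, in the form of Definition~\ref{definf}, and \eqref{main} is an equivalence of $E_{n+2}$-algebras. The precise and more general statement is Theorem~\ref{double}, in which $R$ may be a ring spectrum. In particular, the double center is fully commutative and does not depend on $n$.

Let us mention some cases. The center of the sheaf of Hochschild cochains of a smooth complex variety computes its singular cohomology ring. For a smooth proper variety in characteristic $p$ one gets mod $p$ \'etale cohomology. The double center of a perfect $\bbF_p$-algebra over $\bbZ$ is its ring of Witt vectors. Over the sphere spectrum $\bbS$ the first center $Z_1$ is topological Hochschild cohomology, and we find
\[
Z_2\big(Z_1(\bbZ)\big)\simeq\bbS,\qquad Z_2\big(Z_1(\bbF_p)\big)\simeq\bbS^\wedge_p .
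\]
So the stable homotopy groups of spheres are determined by the $E_2$-ring which Deligne's conjecture assigns to the integers. Formula \eqref{main} also settles whether that conjecture can be improved. For a local complete intersection, the $E_{n+1}$-structure of $Z_n(A)$ extends to an $E_{n+2}$-structure only in the \'etale case.

The closest earlier result is due to Beraldo \cite{Be}. In characteristic zero, he identified the Drinfeld center of the category of modules over the Hochschild cochains of a complete intersection $Y$ with a category of $D$-modules on the loop space of $Y$. For smooth affine $Y$, the endomorphisms of the unit then give de Rham cohomology. The case $n=1$ of \eqref{main} in characteristic zero should therefore be credited to him. For smooth algebras in characteristic zero and arbitrary $n$, the formula is what one expects from higher formality \cite{CW}. Related results on rings of differential operators, valid in positive characteristic, are in \cite{Ji,Mun}. For a surjection $R\to A$ the right side of \eqref{main} is a completion of $R$, and our theorem is a higher analogue of the double centralizer theorems of Dwyer, Greenlees and Iyengar \cite{DGI} and Efimov \cite{Ef}.

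Our proof uses neither formality nor $D$-modules. Each $E_{n+1}$-algebra $Q$ acting on $A$ has a commutant $Q'$, and the double center is the double commutant $R''$ of the ground ring. The main observation is that commutants do not depend on the ground ring over which they are formed. We resolve $R$ by higher Hochschild complexes of $A$ indexed by complete bipartite graphs, and show that the commutants of these complexes resolve $Z_n(A)$. Each term of the resolution is an $A$-algebra, although the maps between the terms are not $A$-linear. Its double commutant can thus be formed over $A$, where it is a double Koszul dual. The limit of the resolution is a completed Amitsur complex, as in Bhatt's work \cite{Bh} on derived de Rham cohomology.

We close with a problem that we leave open. Some hypothesis on the singularities is needed in \eqref{main}. Theorem~\ref{converse} shows that, for an Artinian monomial algebra over $\bbC$ and $n=1$, the formula holds exactly when the algebra is a complete intersection. We expect the word `monomial' to be superfluous.

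\begin{conjecture}
A finite-dimensional local commutative $\bbC$-algebra $A$ with $Z_2(Z_1(A))\simeq\bbC$ is a complete intersection.
\end{conjecture}

\section{Higher Hochschild complexes and infinitesimal cohomology}

We work with $\infty$-categories, following \cite{HA}. Throughout the paper $X$ is a noetherian topological space of finite Krull dimension, and $V$ is the symmetric monoidal category of sheaves of spectra on $X$. A reader interested only in rings may take $X$ to be a point.

A {\em ring\/} is an $E_\infty$-algebra in $V$. Ordinary commutative rings, and sheaves of them, are rings in this sense. Tensor products, limits and colimits are derived, and $\Hom$ is the internal hom. An object is {\em $c$-connective\/} if its homotopy sheaves $\pi_i$ vanish for $i<c$, and {\em $d$-truncated\/} if they vanish for $i>d$. It is {\em bounded\/} if both hold for some $c$ and $d$. Homotopy sheaves detect equivalences. The sections of a $c$-connective object over any open set are $(c-\dim X)$-connective \cite[\S7.2.4]{HTT}. Hence the limit of a tower of $c$-connective objects is $(c-\dim X-1)$-connective.

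\subsection{Higher Hochschild complexes and Adams completions}

Let $R\to A$ be a map of rings and $K$ a space. We denote by $K\odot_RA$ the colimit, in commutative $R$-algebras, of the constant $K$-diagram with value $A$. For instance, $S^0\odot_RA=A\ot_RA$, and $S^1\odot_RA$ is the Hochschild chain complex. A base point of $K$ makes $K\odot_RA$ an augmented $A$-algebra. Wedges then go to tensor products over $A$, and the suspension goes to the bar construction $\Br(B)=A\ot_BA$.

An augmented $A$-algebra $B$ is {\em connected\/} if its augmentation ideal $\overline B$ is $1$-connective. If $R$ and $A$ are connective and $K$ is connected, then $K\odot_RA$ is connected.

The {\em Amitsur complex\/} of a ring map $C\to D$ is the cosimplicial ring $\Am^q(D/C):=D^{\ot_C(q+1)}$. Its totalization $C^\wedge_D$ is the {\em Adams completion}. For ring maps $R\to P\to A$ one has $K\odot_PA\simeq(K\odot_RA)\ot_{K\odot_RP}P$. Since colimits commute with each other, this gives
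\begin{equation}\label{amitsur}
K\odot_{\Am^\bullet(P/R)}A\ \simeq\ \Am^\bullet\big(K\odot_PA\,/\,K\odot_RA\big).
\end{equation}

\begin{lemma}\label{adams}
Let $C\to D$ be a map of connective rings with fiber $I$.
\begin{itemize}
\item[(i)] The fibers of the maps $C\to\Tot_q\Am^\bullet(D/C)$ form the tower $\{I^{\ot_C(q+1)}\}$, with transition maps induced by $I\to C$.
\item[(ii)] If $\pi_0C\to\pi_0D$ is an isomorphism, then $C\simeq C^\wedge_D$.
\item[(iii)] The same holds if $C\to D$ is a surjection of ordinary rings with nilpotent kernel.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is standard, see \cite[\S2]{MNN}. In (ii), the module $I$ is connective and $I\to C$ is zero on $\pi_0$, so it factors through $\tau_{\geq1}C$. The map $I^{\ot2q}\to I^{\ot q}$ therefore factors through a $q$-connective module, and the limit of the tower vanishes. For (iii), consider the $C$-modules $M$ with $M\simeq\Tot(M\ot_C\Am^\bullet(D/C))$. They include all $D$-modules and are closed under extensions, so they include $C$.
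\end{proof}

\subsection{Infinitesimal cohomology}

Let $K_{p,q}$ be the join of the sets $\{0,\dots,p\}$ and $\{0,\dots,q\}$, that is, the complete bipartite graph. It is homotopy equivalent to a wedge of $pq$ circles. For a map $R\to A$ of connective rings we have a bicosimplicial ring over $A$,
\begin{equation}\label{Bpq}
B^{p,q}:=K_{p,q}\odot_RA\ \simeq\ \Am^q\big(A\,/\Am^p(A/R)\big),\qquad B^{0,0}=A.
\end{equation}

\begin{definition}\label{definf}
The {\em infinitesimal cohomology\/} of $A$ over $R$ is the ring
\[
\Inf(A/R):=\lim_{\Delta\times\Delta}B^{p,q}\ \simeq\ \Tot\big(\Am^\bullet(A/R)^\wedge_A\big).
\]
\end{definition}

This is the completed Amitsur complex considered in \cite{Bh}. Other derived forms of infinitesimal cohomology can be found in \cite{TV,An}. The next two propositions justify the name.

\begin{proposition}\label{infprop}
Let $R\to P\to A$ be maps of connective rings.
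\begin{itemize}
\item[(i)] If $\pi_0R\to\pi_0A$ is surjective, then $\Inf(A/R)\simeq R^\wedge_A$.
\item[(ii)] In general, $\Inf(A/R)\simeq\Tot\Inf\big(A/\Am^\bullet(P/R)\big)$.
\end{itemize}
\end{proposition}

\begin{proof}
In (i), each map $\Am^p(A/R)\to A$ is an isomorphism on $\pi_0$, and we apply Lemma~\ref{adams}(ii). In (ii), the map $K\odot_RA\to K\odot_PA$ is an isomorphism on $\pi_0$ for connected $K$. By the same lemma, the totalization of \eqref{amitsur} is $K\odot_RA$. Now take the limit over $K=K_{p,q}$.
\end{proof}

\begin{proposition}\label{classical}
Let $X$ be a scheme of finite type over an ordinary noetherian ring $R$. Then the global sections of $\Inf({\mathcal O}_X/R)$ are equivalent to the cohomology $R\Gamma_{\rm inf}(X/R)$ of the structure sheaf of the infinitesimal site. Likewise $\Inf(A/R)\simeq R\Gamma_{\rm inf}(\Spec A/R)$ for a finitely generated $R$-algebra $A$.
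\end{proposition}

\begin{proof}
We start with the affine case. The ring $R\Gamma_{\rm inf}(\Spec A/R)$ is the limit of $A_1$ over the diagrams $A\to A_0\leftarrow A_1$ of $R$-algebras whose second map is surjective with nilpotent kernel. By Proposition~\ref{infprop}(i) and Lemma~\ref{adams}(iii), $\Inf(A_0/A_1)\simeq A_1$. This gives a map
\[
\Inf(A/R)\to R\Gamma_{\rm inf}(\Spec A/R),
\]
natural in $A$ and $R$.

Choose a surjection $P\to A$ from a finitely generated polynomial $R$-algebra. Both sides are the totalizations of their values on the ground rings $\Am^m(P/R)$. On the left this is Proposition~\ref{infprop}(ii), and on the right it is the \v Cech--Alexander complex \cite{Gr}. So we may assume that $R\to A$ is surjective. Our map then goes from the Adams completion of a noetherian ring along a quotient to its adic completion. It is an equivalence by Carlsson's theorem \cite[Theorem~4.4]{Ca}.

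For connected $K$ and $f\in A$, all points of $K$ send $f$ to the same element of $\pi_0(K\odot_RA)$. Therefore $K\odot_R(A[1/f])\simeq(K\odot_RA)[1/f]$. So $K\odot_R{\mathcal O}_X$ is quasicoherent, with sections $K\odot_RA$ over an affine open $\Spec A$. Limits of sheaves are computed on sections, and the global statement follows from the natural affine one.
\end{proof}

\section{Tame modules and tame algebras}

From now on $A$ is a bounded connective ring, unless stated otherwise. For an $A$-module $M$ we put $M^\vee:=\Hom_A(M,A)$. A module is {\em perfect\/} if it is locally a retract of a finite cell module. Perfect modules are dualizable and bounded.

\begin{definition}
An $A$-module $M$ is {\em tame\/} if, for every $c$, there is a map from $M$ to a perfect module with $c$-connective fiber.
\end{definition}

Observe that it is enough to have such maps to tame modules.

\begin{lemma}\label{tame}
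\leavevmode
\begin{itemize}
\item[(i)] Let $\{M_j\}$ be a tower of $A$-modules under $M$ such that the connectivity of the fiber of $M\to M_j$ tends to infinity. Then $M\simeq\lim M_j$ and $\colim M_j^\vee\simeq M^\vee$.
\item[(ii)] Tame modules are closed under shifts, fibers and tensor products.
\item[(iii)] For tame $M$ and $N$, the canonical maps $M\to M^{\vee\vee}$ and $M^\vee\ot_AN^\vee\to(M\ot_AN)^\vee$ are equivalences. Hence duality is exact, symmetric monoidal and fully faithful on tame modules.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The limit of the fibers vanishes. If $A$ is $d$-truncated, the dual of a $c$-connective module is $(d-c)$-truncated. So the colimit of the duals of the fibers vanishes too.

(ii) Shifts are clear. We use the following remark. A map from a tame module $M$ to a bounded module factors through any map $M\to P$ whose fiber is sufficiently connective, because it is null on that fiber.

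Let $f:M\to N$ be a map of tame modules. Choose $N\to Q$ with $Q$ perfect and with $c$-connective fiber. By the remark, we can choose $M\to P$ of the same kind and a map $g:P\to Q$ compatible with $f$. The induced map from the fiber of $f$ to the fiber of $g$ has $(c-1)$-connective fiber, so the fiber of $f$ is tame. If $M$ and $N$ are $b$-connective and $c\geq b$, the fiber of $M\ot_AN\to P\ot_AQ$ is $(b+c)$-connective. So $M\ot_AN$ is tame.

(iii) By the remark, there are towers $\{P_j\}$ under $M$ and $\{Q_j\}$ under $N$ which are as in (i) and consist of perfect modules. Then $\{P_j\ot_AQ_j\}$ is such a tower under $M\ot_AN$. Both claims hold for perfect modules, and they pass to $M$ and $N$ by (i). Finally,
\[
\Map(N^\vee,M^\vee)\simeq\Map(M,N^{\vee\vee})\simeq\Map(M,N).\qedhere
\]
\end{proof}

\begin{definition}
Let $R$ be a connective ring. A bounded connective commutative $R$-algebra $A$ is {\em tame over $R$\/} if the $A$-module $S^m\odot_RA$ is tame for each $m\geq1$.
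\end{definition}

\begin{proposition}\label{lci}
Let $R$ be an ordinary ring. Let $A$ be an ordinary commutative $R$-algebra, or the structure sheaf of an $R$-scheme with underlying space $X$. If the cotangent complex $L_{A/R}$ is perfect, then $A$ is tame over $R$. If moreover $R=\bbZ$, then $A$ is also tame over $\bbS$.
\end{proposition}

The hypothesis holds, in particular, for smooth algebras and for local complete intersections, which need not be flat over $R$.

\begin{proof}
The algebra $B=S^m\odot_RA$ is a connected augmented simplicial commutative $A$-algebra, with derived indecomposables $L_{A/R}[m]$. Filter it by the derived powers $I^j$ of its augmentation ideal. By Quillen's convergence theorem \cite[\S6]{Qu},
\begin{equation}\label{quillen}
I^j\mbox{ is $j$-connective},\qquad I^j/I^{j+1}\simeq{\rm LSym}^j_A\big(L_{A/R}[m]\big).
\end{equation}
The filtration is functorial and commutes with localization, so it exists for schemes as well. Derived symmetric powers of connective perfect complexes are perfect. The maps $B\to B/I^j$ therefore show that $B$ is tame.

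Now let $R=\bbZ$, and put $C:=S^m\odot_\bbS A$ and $H:=S^m\odot_\bbS\bbZ$. Then $C\ot_H\bbZ\simeq B$ and $\pi_0H=\bbZ$. The groups $\pi_iH$ are finitely generated, by Serre's finiteness theorem. The $A$-module $C\ot_H\tau_{\leq j}H$ is a finite extension of the tame modules $B\ot_\bbZ\pi_iH[i]$, so it is tame. The map to it from $C$ has $(j+1)$-connective fiber, so $C$ is tame.
\end{proof}

\section{Centralizers, centers and commutants}

\subsection{Centralizers and centers}

For a ring $\Lambda$, let $\Alg_k(\Lambda)$ be the symmetric monoidal category of $E_k$-algebras in $\Lambda$-modules. Its associative algebras form $\Alg_{k+1}(\Lambda)$. We need three facts from \cite[\S5.3.1]{HA}.

\begin{itemize}
\item[(C1)] Each map $f:Q\to Y$ in $\Alg_k(\Lambda)$ has a {\em centralizer\/} $\frz(f)\in\Alg_k(\Lambda)$. Maps $W\to\frz(f)$ are the same as extensions of $f$ to maps $W\ot_\Lambda Q\to Y$ in $\Alg_k(\Lambda)$.
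\item[(C2)] The {\em center\/} $Z_k(Y/\Lambda):=\frz({\rm id}_Y)$ is canonically an object of $\Alg_{k+1}(\Lambda)$. Maps $Q\to Z_k(Y/\Lambda)$ in $\Alg_{k+1}(\Lambda)$ are the same as $Q$-module structures on the object $Y$ of $\Alg_k(\Lambda)$.
\item[(C3)] The evaluation $Z_k(Y/\Lambda)\ot_\Lambda Y\to Y$ identifies $Z_k(Y/\Lambda)$ with the endomorphism object of $Y$ as an operadic $E_k$-module over itself.
\end{itemize}

We fix $n\geq1$, and for a ring map $P\to A$ we abbreviate $Z_P:=Z_n(A/P)$. Since $A$ is commutative, its operadic modules relative to $P$ are the modules over $S^{n-1}\odot_PA$, see \cite[\S3]{Fr} and \cite[\S5.5.3]{HA}. So (C3) becomes
\begin{equation}\label{formula}
Z_P\ \simeq\ \Hom_{S^{n-1}\odot_PA}(A,A)\ \simeq\ (S^n\odot_PA)^\vee .
\end{equation}
This identification is induced by the evaluation, so it is natural with respect to restriction of scalars in $P$. For $n=1$ it gives the Hochschild cochain complex. Notice that $Z_A=A$.

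\subsection{Commutants}

Let $\Lambda\to A$ be any map of rings; $\Lambda$ need not be connective. By (C2), the slice category
\[
\Act(\Lambda):=\Alg_{n+1}(\Lambda)_{/Z_\Lambda}
\]
is the category of $E_{n+1}$-algebras acting $\Lambda$-linearly on the $E_n$-algebra $A$. Its initial object is $\Lambda$ and its terminal object is $Z_\Lambda$. Geometric realizations and totalizations in it are computed on the underlying modules.

\begin{definition}
A {\em pairing\/} of $Q_1,Q_2\in\Act(\Lambda)$ is a map $Q_1\ot_\Lambda Q_2\to Z_\Lambda$ in $\Alg_{n+1}(\Lambda)$, together with identifications of its restrictions to $Q_1$ and $Q_2$ with the structure maps. The {\em commutant\/} $Q'\in\Act(\Lambda)$ of $Q$ is the centralizer of $Q\to Z_\Lambda$, with its canonical map to $Z_\Lambda$.
\end{definition}

By (C1), both $\Map(Q_1,Q_2')$ and $\Map(Q_2,Q_1')$ are the space of pairings of $Q_1$ and $Q_2$. The contravariant functor $Q\mapsto Q'$ is therefore adjoint to itself. It takes colimits to limits, and there is a natural unit $\eta_Q:Q\to Q''$.

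\begin{example}\label{initial}
We have $\Lambda'=Z_\Lambda$ and $(Z_\Lambda)'=Z_{n+1}(Z_\Lambda/\Lambda)$. So the double center is the double commutant $\Lambda''$.
\end{example}

Consider ring maps $\Lambda\to P\to A$. The symmetric monoidal category $\Alg_n(P)$ is the category of $P$-modules in $\Alg_n(\Lambda)$. Hence, for $Y\in\Alg_{n+1}(P)$, a $Y$-module in $\Alg_n(P)$ is the same as a $Y$-module in $\Alg_n(\Lambda)$. By (C2) we obtain a map $Z_P\to Z_\Lambda$ and a natural fiber sequence of spaces of $E_{n+1}$-maps
\begin{equation}\label{fibseq}
\Map_P(Y,Z_P)\to\Map_\Lambda(Y,Z_\Lambda)\to\Map_\Lambda(P,Z_\Lambda),
\end{equation}
the fiber being taken over the given action of $P$. Restriction of scalars defines a functor $u:\Act(P)\to\Act(\Lambda)$ which takes pairings to pairings.

\begin{proposition}\label{base}
For each $Q\in\Act(P)$, the map $u(Q')\to(uQ)'$ induced by the universal pairing is an equivalence. Under these equivalences $u(\eta_Q)$ corresponds to $\eta_{uQ}$.
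\end{proposition}

\begin{proof}
Let $W\in\Alg_{n+1}(\Lambda)$. Compare the sequences \eqref{fibseq} for $Y=Q$ and for $Y=W\ot_\Lambda Q\simeq(W\ot_\Lambda P)\ot_PQ$. They have the same base. So $\Lambda$-linear extensions of $Q\to Z_\Lambda$ to $W\ot_\Lambda Q$ are the same as $P$-linear extensions of $Q\to Z_P$ to $(W\ot_\Lambda P)\ot_PQ$. By (C1) this means that
\[
\Map_\Lambda\big(W,(uQ)'\big)\simeq\Map_P(W\ot_\Lambda P,Q')\simeq\Map_\Lambda\big(W,u(Q')\big),
\]
which is the first claim. Thus $u$ preserves universal pairings. The unit is the map that classifies the transpose of the universal pairing, so $u$ preserves units.
\end{proof}

\begin{example}\label{commutative}
By means of the map $A=Z_A\to Z_\Lambda$, every commutative $\Lambda$-algebra $P$ over $A$ is functorially an object of $\Act(\Lambda)$. It is the image under $u$ of the initial object of $\Act(P)$. By Proposition~\ref{base},
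\[
P'\simeq Z_P .
\]
This is natural in $P$. Indeed, both sides represent the functor sending $W\in\Alg_{n+1}(\Lambda)$ to the space of its actions on the $P$-module $A$ in $\Alg_n(\Lambda)$, and this functor depends on $P$ by restriction of scalars.
\end{example}

\section{Koszul duality and double commutants}

In this section the ground ring is $A$ itself, and $k:=n+1$. Let $\calC_j$ be the category of augmented $E_j$-algebras over $A$. Then $\Act(A)=\calC_k$, and the commutant is the Koszul dual.

We recall the following from \cite[\S\S5.2.2, 5.2.3, 5.2.5]{HA}. The bar construction is a symmetric monoidal functor $\Br:\calC_j=\Alg(\calC_{j-1})\to\coAlg(\calC_{j-1})$, left adjoint to the cobar construction. Its iterate $\Br^k$ takes augmented $E_k$-algebras to coaugmented $E_k$-coalgebras. It sends the free algebra on a module $M$ to a coalgebra with underlying module $A\oplus M[k]$. There is a natural equivalence of augmented $E_k$-algebras
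\begin{equation}\label{koszul}
Q'\simeq(\Br^kQ)^\vee .
\end{equation}
The skeleta give an exhaustive increasing filtration of $\overline{\Br Q}$ with quotients
\begin{equation}\label{skeleta}
\overline Q{}^{\,\ot_Aq}[q],\quad q\geq1 .
\end{equation}
In particular, on connected algebras $\Br$ raises the connectivity of the augmentation ideal by one.

The following lemma is known, see for instance \cite{Ma}. We include the argument.

\begin{lemma}\label{barff}
The functor $\Br^k$ is fully faithful on connected algebras.
\end{lemma}

\begin{proof}
The forgetful functor $\calC_{j-1}\to\calC_0$ is conservative and preserves tensor products, realizations and totalizations. So the unit of the bar-cobar adjunction at $Q\in\calC_j$ is, on underlying modules, the coaugmentation of the cobar resolution $[q]\mapsto A^{\ot_Q(q+1)}$ of the left $Q$-module $Q$. As in Lemma~\ref{adams}(i), the map from $Q$ to the $q$th partial totalization has fiber $\overline Q{}^{\,\ot_Q(q+1)}$. If $Q$ is connected, this fiber is $(q+1)$-connective, and the unit is an equivalence. Thus $\Br$ is fully faithful on connected algebras.

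The functor $\Br^k$ is $\Br$ followed by $\coAlg(\Br^{k-1})$. A fully faithful monoidal functor induces a fully faithful functor on coalgebras, so the lemma follows by induction.
\end{proof}

\begin{proposition}\label{bidual}
Let $B$ be a connected augmented $E_k$-algebra over $A$ such that the module $\Br^kB$ is tame. Then $\eta_B:B\to B''$ is an equivalence in $\Act(\Lambda)$ for every ring map $\Lambda\to A$.
\end{proposition}

Over a field, biduality results of this kind are due to Lurie \cite[\S4.4]{DAGX}.

\begin{proof}
By Proposition~\ref{base} we may take $\Lambda=A$. We first show that $B''$ is connected.

Say that an augmented algebra $Q$ has {\em type $c$\/} if $\overline Q\simeq N^\vee$ for a tame $c$-connective module $N$. We claim that if $Q$ has type $c\geq2$, then $\Br Q$ has type $c-1$. By Lemma~\ref{tame}(iii), the quotients \eqref{skeleta} are the duals of the tame modules $N^{\ot q}[-q]$, which are $q(c-1)$-connective. Duality is exact and fully faithful on the stable category of tame modules. So the skeletal filtration is the dual of a tower $\{M_q\}$ of tame modules, where $M_0=0$ and the fiber of $M_q\to M_{q-1}$ is $N^{\ot q}[-q]$.

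Put $M:=\lim M_q$. The connectivity of the fiber of $M\to M_q$ tends to infinity. Hence $M$ is tame and $(c-1)$-connective, and $\overline{\Br Q}\simeq M^\vee$ by Lemma~\ref{tame}(i). This proves the claim.

By \eqref{koszul}, $B'$ has type $k+1$. So $\Br^k(B')$ has type $1$, say with reduced part $N^\vee$. Then $\overline{B''}\simeq N^{\vee\vee}\simeq N$ is $1$-connective, as asserted.

Now let $F$ be the free $E_k$-algebra on $A[1]$. Composition with $\eta_B$ is the map
\[
\Map(F,B)\to\Map(\Br^kF,\Br^kB)\to\Map(B',F')\simeq\Map(F,B'').
\]
The first arrow is an equivalence by Lemma~\ref{barff}. The coalgebras $\Br^kF$ and $\Br^kB$ are tame as modules, so the second arrow is an equivalence by Lemma~\ref{tame}(iii). Therefore $\overline B\to\overline{B''}$ induces an isomorphism on the homotopy groups of global sections in degrees $\geq1$.

Bar constructions, duals and tameness are compatible with restriction to open subsets of $X$, so the same holds over each open subset. Thus $\overline B\to\overline{B''}$ is an isomorphism on homotopy sheaves in degrees $\geq1$. Both modules are $1$-connective, which finishes the proof.
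\end{proof}

\section{The double center of a commutative algebra}

\subsection{A resolution of the center}

The next statement does not require tameness. It is the place where the assumption $n\geq1$ is used.

\begin{proposition}\label{descent}
Let $P\to A$ be a ring map with $P$ connective. Restriction of scalars induces an equivalence of $E_{n+1}$-algebras
\[
\colim_{[q]\in\Delta^{\rm op}}Z_{\Am^q(A/P)}\ \simeq\ Z_P .
\]
\end{proposition}

\begin{proof}
It suffices to check this on underlying modules. Put $C:=S^n\odot_PA$. By \eqref{formula} and \eqref{amitsur}, the map in question is
\[
\colim_{\Delta^{\rm op}}\Am^\bullet(A/C)^\vee\ \simeq\ \colim_q\big(\Tot_q\Am^\bullet(A/C)\big)^\vee\longrightarrow C^\vee .
\]
Since $n\geq1$, the algebra $C$ is connected. By Lemma~\ref{adams}(i), the fiber of $C\to\Tot_q\Am^\bullet(A/C)$ is $(q+1)$-connective. Now apply Lemma~\ref{tame}(i).
\end{proof}

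Let $R\to A$ be a map with $R$ connective. Applying the proposition to $P=R$ and to each $P=\Am^p(A/R)$, we obtain for the rings \eqref{Bpq}
\begin{equation}\label{resolution}
\colim_{(\Delta\times\Delta)^{\rm op}}Z_{B^{p,q}}\ \simeq\ Z_R .
\end{equation}

\subsection{The main theorem}

\begin{theorem}\label{double}
Let $R$ be a connective ring, let $A$ be tame over $R$, and let $n\geq1$. Then $Z_n(A/R)$ is canonically an $E_{n+1}$-algebra over $\Inf(A/R)$. The map
\[
\Inf(A/R)\longrightarrow Z_{n+1}\big(Z_n(A/R)/R\big)
\]
which classifies this structure is an equivalence of $E_{n+2}$-algebras over $R$.
\end{theorem}

\begin{proof}
Put $T:=\Inf(A/R)$. As $T$ is the limit of the $B^{p,q}$, these form a diagram of commutative $T$-algebras over $A$, and hence a diagram in $\Act(T)$. Define
\[
Y:=\colim_{(\Delta\times\Delta)^{\rm op}}(B^{p,q})'\ \in\ \Act(T).
\]
Let $u:\Act(T)\to\Act(R)$ be the restriction. By Proposition~\ref{base}, Example~\ref{commutative} and \eqref{resolution}, the structure map $uY\to Z_R$ is an equivalence. This makes $Z_R$ an $E_{n+1}$-algebra over $T$.

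Let us compute the commutant of $Y$. Fix $p$ and $q$, and choose a morphism $([0],[0])\to([p],[q])$. It gives a map $A=B^{0,0}\to B^{p,q}$ of $T$-algebras over $A$. So $B^{p,q}\in\Act(T)$ is the restriction of a connected augmented $A$-algebra. Since $K_{p,q}$ is a wedge of $pq$ circles,
\[
\Br^{n+1}B^{p,q}\simeq(S^{n+2}\odot_RA)^{\ot_A\,pq},
\]
and this module is tame by Lemma~\ref{tame}(ii). By Proposition~\ref{bidual}, the unit $B^{p,q}\to(B^{p,q})''$ is an equivalence in $\Act(T)$. The unit is a natural transformation on $\Act(T)$ and does not involve the choice we made. Therefore
\[
Y'\ \simeq\ \lim\,(B^{p,q})''\ \simeq\ \lim B^{p,q}\ =\ T
\]
in $\Act(T)$.

Thus $Y'$ is the initial object. The space of its pairings with $Y$ is contractible, so the universal pairing is the structure map $T\ot_TY=Y\to Z_T$. By Proposition~\ref{base}, the restricted pairing
\[
T\ot_RY\longrightarrow Y\simeq Z_R
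\]
is universal too. In other words, the action of $T$ on $Z_R\in\Alg_{n+1}(R)$ exhibits $T$ as the centralizer of the identity of $Z_R$. The $E_{n+2}$-map $T\to Z_{n+1}(Z_R/R)$ which classifies this action by (C2) is therefore an equivalence.
\end{proof}

Together with Propositions~\ref{classical} and~\ref{lci}, the theorem gives

\begin{corollary}\label{schemes}
Let $X$ be a finite-dimensional scheme which is a local complete intersection of finite type over a noetherian ring $R$. Then, for every $n\geq1$,
\[
R\Gamma\big(X,Z_{n+1}(Z_n({\mathcal O}_X))\big)\simeq R\Gamma_{\rm inf}(X/R),
\]
the centers being formed in sheaves of $R$-modules. For $X=\Spec A$ one also has $Z_{n+1}(Z_n(A/R)/R)\simeq R\Gamma_{\rm inf}(X/R)$.
\end{corollary}

\subsection{Examples}

Below, `double center' refers to an arbitrary $n\geq1$.

\begin{example}
For $R=\bbC$, infinitesimal cohomology is singular cohomology \cite{Gr,Ha,Bh}. So the hypercohomology of the double center of ${\mathcal O}_X$ is the ring $H^*(X(\bbC),\bbC)$, for any $X$ as in Corollary~\ref{schemes}. If $X$ is smooth and proper over an algebraically closed field $R$ of characteristic $p$, it is $H^*_{\text{\'et}}(X,\bbF_p)\ot R$, by a theorem of Ogus \cite{Og}.
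\end{example}

\begin{example}\label{artin}
Let $R$ be a field and $A\neq0$ a finite-dimensional commutative algebra for which $A\ot_RA\to A$ has nilpotent kernel. By Lemma~\ref{adams}(iii) and faithfully flat descent, $\Inf(A/R)\simeq R$. If $A$ is a complete intersection, its double center is therefore $R$. This applies to Artinian local complete intersections with residue field $R$, and to all finite purely inseparable field extensions.
\end{example}

\begin{example}\label{witt}
Let $A=R/I$, where $I$ is generated by a finite regular sequence. Then $A$ is a perfect $R$-module, so $R\to R^\wedge_A$ becomes an equivalence after tensoring with $A$. As $R^\wedge_A$ is a limit of $A$-modules, it is the $I$-adic completion of $R$. By Proposition~\ref{infprop}(i), this completion is the double center of $A$ over $R$.

Now let $E$ be a perfect $\bbF_p$-algebra, and let $A$ be $E$ or its quotient by a nonzerodivisor $t$. Then $A$ is a quotient of the ring $W(E)$ of Witt vectors by a regular sequence. Since $L_{E/\bbF_p}=0$, we have $L_{A/\bbZ}\simeq L_{A/W(E)}$. So $A$ is tame over $\bbZ$ and, by \eqref{quillen}, the rings $B^{p,q}$ are the same over $\bbZ$ and over $W(E)$. The double center of $E$ over $\bbZ$ is thus $W(E)$, and that of $E/t$ is the $(p,[t])$-adic completion of $W(E)$. In particular, the double center of ${\mathcal O}_{\bbC_p}/p$ over $\bbZ$ is Fontaine's ring $A_{\rm inf}$.
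\end{example}

\begin{example}\label{sphere}
The rings $\bbZ$ and $\bbF_p$ are tame over $\bbS$ by Proposition~\ref{lci}. By Proposition~\ref{infprop}(i), their double centers are Adams completions of $\bbS$. The first is $\bbS$ by Lemma~\ref{adams}(ii), and the second is the $p$-complete sphere \cite{Bo}:
\[
Z_{n+1}\big(Z_n(\bbZ/\bbS)/\bbS\big)\simeq\bbS,\qquad Z_{n+1}\big(Z_n(\bbF_p/\bbS)/\bbS\big)\simeq\bbS^\wedge_p .
\]
Neither spectrum is a $\bbZ$-module. By (C2), neither $Z_n(\bbZ/\bbS)$ nor $Z_n(\bbF_p/\bbS)$ comes from an $E_{n+1}$-algebra in chain complexes.
\end{example}

\begin{example}
The theorem also applies to quantizations. Let $A_\hbar$ be an $\hbar$-complete $E_n$-algebra over $\bbC[[\hbar]]$ whose reduction modulo $\hbar$ is a finitely generated polynomial ring. Since $\bbC$ is a perfect $\bbC[[\hbar]]$-module, (C3) shows that centers commute with reduction modulo $\hbar$. It also shows that they preserve completeness. The unit map from $\bbC[[\hbar]]$ to the double center of $A_\hbar$ is an equivalence modulo $\hbar$, hence an equivalence.
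\end{example}

\section{The double center and Deligne's conjecture}

In this section $X$ is a point, and we write $H^i$ for $\pi_{-i}$.

\subsection{Optimality of Deligne's conjecture}

\begin{corollary}\label{optimal}
Let $A$ be tame over $R$. The $E_{n+1}$-algebra $Z_n(A/R)$ extends to an $E_{n+2}$-algebra over $R$ if and only if $S^n\odot_RA\simeq A$. For a local complete intersection of finite type over a noetherian ring, this happens if and only if $A$ is \'etale over $R$.
\end{corollary}

\begin{proof}
If $S^n\odot_RA\simeq A$, then $Z_R\simeq A$ is commutative. Conversely, an $E_{n+2}$-structure makes $Z_R$ a module over itself in $\Alg_{n+1}(R)$. By (C2), the evaluation at the unit $Z_{n+1}(Z_R/R)\to Z_R$ then has a section.

In the notation of the proof of Theorem~\ref{double}, this evaluation is the unit map $T\to Y$. It factors through the term $(B^{0,0})'=A$ of the colimit. So $A\to Z_R$ has a section. By \eqref{formula}, this map is the inclusion of a direct summand whose complement is the dual of the augmentation ideal of $S^n\odot_RA$. The complement must vanish, and then so does the ideal, by Lemma~\ref{tame}(iii).

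For ordinary rings, \eqref{quillen} shows that the condition is equivalent to $L_{A/R}=0$. This gives the last sentence.
\end{proof}

\subsection{Deformations of the center}

Let $\bbT_Z$ denote the tangent complex of an $E_k$-algebra $Z$ over $R$, that is, its complex of derived derivations. Francis proved in \cite[Theorem~1.1]{Fr} that there is a fiber sequence
\begin{equation}\label{francis}
Z[k-1]\to\bbT_Z\to Z_k(Z/R)[k].
\end{equation}
From Theorem~\ref{double} we therefore get

\begin{corollary}
If $A$ is tame over $R$ and $Z=Z_n(A/R)$, there is a fiber sequence
\[
Z[n]\to\bbT_Z\to\Inf(A/R)[n+1].
\]
For $n=1$, the group $H^1(\bbT_Z)$ of first order deformations of the Hochschild complex as an $E_2$-algebra lies in an exact sequence
\[
H^2\Inf(A/R)\to\HH^2(A)\to H^1(\bbT_Z)\to H^3\Inf(A/R)\to\HH^3(A).
\]
\end{corollary}

\subsection{Beyond complete intersections}

Sequence \eqref{francis} can also be used to show that a double center is nontrivial. Recall from Example~\ref{artin} that $\Inf(A/\bbC)\simeq\bbC$ for every finite-dimensional local commutative $\bbC$-algebra $A$. All centers below are taken over $\bbC$.

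\begin{proposition}\label{socle}
Let $A$ be a finite-dimensional local commutative $\bbC$-algebra with $H^2\big(Z_2(Z_1(A))\big)=0$. Then every derivation of $A$ acts on the socle of $A$ by a scalar.
\end{proposition}

\begin{proof}
By the formality of the little disks operad \cite{LV}, we may represent $Z:=Z_1(A)$ by a differential graded Gerstenhaber algebra $G$. Its cohomology is $\HH^*(A)$ with the classical product and bracket \cite{Fa}. In particular $[\xi,f]=\pm\xi(f)$ for $\xi\in\HH^1(A)=\Der(A)$ and $f\in\HH^0(A)=A$.

The action of derivations on $H^0(G)$ defines a linear map
\[
r:H^0(\bbT_Z)\to\Der(A).
\]
It is surjective, since the bracket with a cocycle of degree one is a derivation of $G$. By \eqref{francis} and our hypothesis, $H^0(\bbT_Z)$ is a quotient of the finite-dimensional space $H^1(Z)=\Der(A)$. So $r$ is bijective.

The rotation of little disks induces a derivation of degree $-1$ of the Gerstenhaber operad, which sends the product to the bracket and kills the bracket. Let $\epsilon$ be a variable of degree $1$ with $\epsilon^2=0$. Then $G\oplus\epsilon G$ is a differential graded Gerstenhaber algebra for the $\epsilon$-linear extensions of the bracket and of the new product $ab\pm\epsilon[a,b]$. It is a square-zero extension of $G$ by $G[-1]$, so it is classified by an element $\delta\in H^0(\bbT_Z)$.

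The extension splits as a complex, so its connecting homomorphism vanishes and $r(\delta)=0$. Hence $\delta=0$, and the extension has a section in the homotopy category of Gerstenhaber algebras. On cohomology the section has the form $a\mapsto a+\epsilon\Delta(a)$, with $\Delta$ of degree $-1$. Its multiplicativity says that
\[
\pm[a,b]=\Delta(ab)-\Delta(a)b\pm a\Delta(b),
\]
with signs depending only on the degrees of $a$ and $b$.

Take for $a$ a derivation $\xi$ and for $b$ an element $f$ of the socle. In characteristic zero, $\xi$ takes values in the maximal ideal. So $\xi\cdot f=0$ in $\HH^1(A)$. Also $\Delta(f)\in\HH^{-1}(A)=0$. Therefore $\xi(f)=\pm\Delta(\xi)f$, and the element $\Delta(\xi)\in A$ acts on the socle by a scalar.
\end{proof}

\begin{theorem}\label{converse}
Let $A=\bbC[x_1,\dots,x_s]/I$, where $I$ is a proper monomial ideal of finite codimension. Then $Z_2(Z_1(A))\simeq\Inf(A/\bbC)$ if and only if $A$ is a complete intersection.
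\end{theorem}

\begin{proof}
One implication is Example~\ref{artin}. Suppose that the double center is $\Inf(A/\bbC)\simeq\bbC$. The socle of $A$ has a basis of monomials, and distinct monomials are distinguished by their eigenvalues under the derivations $x_i\,\partial/\partial x_i$. By Proposition~\ref{socle}, the socle is spanned by a single monomial $x_1^{a_1}\cdots x_s^{a_s}$. The monomials outside $I$ are then exactly its divisors, so $I=(x_1^{a_1+1},\dots,x_s^{a_s+1})$.
\end{proof}

\end{document}
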